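\documentclass[11pt]{amsart}
\usepackage[a4paper,text={147mm,230mm},centering]{geometry}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmx}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\pt}{\mathrm{pt}}
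\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ch}{Ch}
\numberwithin{equation}{section}

\begin{document}
\title{A volume formula for disk potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the polar dual of the Newton polytope of the disk potential of a monotone Lagrangian torus, when bounded, has the same volume as the ambient manifold. No toric degeneration is assumed. The formula applies to every monotone torus in a projective space, a quadric, a toric Fano manifold, a Fano complete intersection, or a Grassmannian. More generally, the Maslov index two disks of one such torus determine the volume polynomial of the manifold.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

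The disk potential $W_L$ of a monotone Lagrangian torus $L$ in a symplectic manifold $X$ is the Laurent polynomial counting holomorphic disks of Maslov index two through a point of $L$. It is the main tool for telling such tori apart, and it is expected to be a chart of the Landau--Ginzburg mirror of $X$. Let $\Delta_L$ be the polar dual of its Newton polytope. For the monotone fiber of a toric Fano manifold, $\Delta_L$ is the moment polytope, by Cho--Oh \cite{CO}.

Most other known potentials come from toric degenerations. Nishinou--Nohara--Ueda \cite{NNU} treated degenerations with small resolutions. Kim \cite{Kim} computed the potential of the Gelfand--Zeitlin torus in a quadric, where no small resolution exists and an extra term appears. Galkin--Mikhalkin \cite{GM} and Cho--Kim--Kim--Park \cite{CKKP} studied Newton polytopes for more singular degenerations, and Venugopalan--Woodward \cite{VW} gave a tropical formula for almost toric four-manifolds. For a torus of this kind one expects, and in these settings largely knows, that $\Delta_L$ is the moment polytope of the central fiber. Its volume then equals that of $X$ because the family is flat.

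Mirror symmetry suggests that \emph{every} monotone torus behaves in this way. Monotone tori should correspond to torus charts of the mirror \cite{Ton}, and the Newton polytope of a chart should define a toric degeneration of $X$ \cite{CCGGK, Prz}. For an arbitrary torus, two general results point in this direction. Tonkonog \cite{Ton} showed that the constant terms of the powers of $W_L$ are Gromov--Witten invariants of $X$. Shelukhin--Tonkonog--Vianna \cite{STV} showed that $\Delta_L$ bounds the flux of linear Lagrangian isotopies of $L$. Neither result determines the size of $\Delta_L$. For instance, replacing each variable by its square preserves all constant terms and divides the volume of the polar dual by $2^n$.

The purpose of this paper is to prove the numerical form of this expectation for arbitrary monotone tori in all dimensions. The argument of \cite{Kim} constrains $W_L$ through its critical values, which must be eigenvalues of quantum multiplication by $c_1$. That route is closed to us, since an arbitrary potential is not known to have a critical point; see \cite{Fai}. Potentials are also usually degenerate along the faces of their Newton polytopes, so that Kouchnirenko-type formulas do not apply.

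We work instead with the oscillatory integrals $\int_\Gamma e^{-tW_L}\Omega$ as $t\to 0$. Their leading term is $(\log 1/t)^n$ times the volume of $\Delta_L$ times the intersection number $d$ of $\Gamma$ with a compact torus. Counting parametrized disks with a constraint on the barycenter of the boundary loop shows that these integrals solve the quantum differential equation. This expresses the leading term as the volume of $X$ times an unknown constant. Finally, counting annuli identifies that constant with a Chern number of the Floer complex of $L$, which is again $\pm d$.

\begin{thmx}[Theorems~\ref{thm_main} and~\ref{thm_bounded}]
Let $(X,\omega)$ be a closed simply connected symplectic manifold of dimension $2n$ with $[\omega]=c_1(X)$, and let $L\subset X$ be a monotone Lagrangian torus. If $\Delta_L$ is bounded, then
$$
\vol(\Delta_L)=\frac{1}{n!}\int_X c_1(X)^n .
$$
If $X$ has a positive Laurent mirror, then $\Delta_L$ is bounded for every monotone torus $L$. This covers toric Fano manifolds, Fano complete intersections in projective spaces, Grassmannians, Fano threefolds with very ample anticanonical bundle, and their products.
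\end{thmx}

\begin{remark}
\begin{itemize}
\item Theorem~\ref{thm_main} is more precise. Keeping track of the homology classes of the disks gives a polytope of volume $\int_X\eta^n/n!$ for every class $\eta$ near $c_1(X)$. As a consequence, $X$ satisfies the Hodge index inequality even if it is not assumed to be K\"ahler (Corollary~\ref{cor_hodge}).
\item If $X=\CP^n$ and the Newton polytope is a simplex, the formula is a higher dimensional Markov equation (Corollary~\ref{cor_markov}).
\item No virtual techniques are used. The analytic inputs are the standard compactness, gluing and orientation theorems for spheres, disks and strips.
\end{itemize}
\end{remark}

\section{Preliminaries on Laurent polynomials}

Let $\Lambda\simeq\Z^n$ be a lattice and let $\T=\mathrm{Hom}(\Lambda,\C^*)$, with coordinates $x_1,\dots,x_n$ and volume form $\Omega=\bigwedge_i dx_i/x_i$. Let $\Log\colon\T\to\Lambda_\R^*$ be the logarithm of the modulus, and put $T_\rho=\Log^{-1}(\rho)$. Volumes in $\Lambda_\R^*$ are normalized so that $\Lambda^*$ has covolume one. We write $\ct$ for the constant term and $\ell=\log(1/t)$.

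We use three facts about semialgebraic sets \cite{BCR}. A semialgebraic map is trivial over each piece of a finite semialgebraic partition of its target. A semialgebraic function of one variable grows at most polynomially. The finite fibers in a semialgebraic family have bounded cardinality.

\subsection{Twisted de Rham modules}

For $W=\sum_w a_w(t)x^w\in\Q[t][\Lambda]$ and $\hbar=\pm1$, set
$$
\cH^\hbar=\Q[t][\Lambda]\Big/\sum_i\Big(\hbar x_i\partial_{x_i}+x_i\frac{\partial W}{\partial x_i}\Big)\Q[t][\Lambda],
\qquad \nabla=\hbar\, t\partial_t+\dot W,
$$
where $\dot W=t\partial_tW$. The operator $\nabla$ commutes with the defining operators, so it acts on $\cH^\hbar$. The functional
$$
p(f)=\ct(fe^{W})=\frac{1}{(2\pi i)^n}\int_{T_\rho}fe^{W}\Omega
$$
is well defined on $\cH^+$, and its values are entire functions of $t$.

\subsection{Rapid decay cycles}

\begin{lemma}\label{lem_cycle}
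Let $V\in\Q[t^{\pm1}][\Lambda]$ have the origin in the interior of its Newton polytope. There are constants $t_0\le 1/2$ and $C$, and a semialgebraic family of locally finite $n$-cycles $\Gamma_t\subset\T$ for $0<t\le t_0$, with the following properties.
\begin{enumerate}
\item $\Gamma_t$ is the sum of a compact chain on which $|V_t|\le t^{-C}$ and a chain on which $V_t$ is real and positive.
\item Over each compact interval of values of $t$, the function $V$ is proper on the family.
\item The intersection number $d=\Gamma_t\cdot T_\rho$ is non-zero.
\end{enumerate}
\end{lemma}

\begin{proof}
For $t_0$ small and $C_0$ large, the map $(x,t)\mapsto(V_t(x),t)$ is semialgebraically trivial over $\{0<t\le t_0,\ \lambda\in[t^{-C_0},\infty)\}$. We may also assume that the pairs $(\T,V_t^{-1}(t^{-C_0}))$ form a trivial family, that $|V_t|<t^{-C_0}$ on $T_0$, and that $V_{t_0}$ has the same Newton polytope as $V$. Given a relative cycle at $t_0$, transport it to all $t$ and extend its boundary along the ray. This gives (1) and (2). It remains to find, for some large $\lambda$, a class in $H_n(\T,V_{t_0}^{-1}(\lambda))$ with non-zero intersection with $T_0$.

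Choose a smooth compactification $\overline\T$ with simple normal crossing boundary $B$ on which $V_{t_0}$ extends to a morphism to $\CP^1$. For generic $\lambda$ the fiber $F$ over $\lambda$ is smooth and transverse to $B$. The form $\Omega$ has at most simple poles, and a divisor along which it has a pole defines a monomial valuation. Along such a divisor $V_{t_0}$ has a pole, because the origin is interior to the Newton polytope. Hence $\Omega/(V_{t_0}-\lambda)$ is holomorphic on $\overline\T\setminus F$. It restricts to zero on $B$, and its integral over $T_0$ is non-zero for large $\lambda$. So $[T_0]\neq0$ in $H_n(\overline\T\setminus F,B\setminus F;\Q)$. The intersection pairing between this group and $H_n(\overline\T\setminus B,F\setminus B;\Q)$ is perfect, which gives the required class.
\end{proof}

Take $N\ge C$ so large that $W=t^NV=\sum a_w(t)x^w$ is divisible by $t$, and put
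$$
\Delta_W=\{u\in\Lambda_\R^*:\ \ord_t a_w+\langle u,w\rangle\ge0\ \text{ whenever }a_w\ne0\}.
$$

\begin{lemma}\label{lem_tropical}
The functional $g(f)=\int_{\Gamma_t}fe^{-W_t}\Omega$ is well defined on $\cH^-$ and satisfies $-t\partial_t\,g(f)=g(\nabla f)$. As $t\to0$,
$$
g(1)=\pm\, d\,\vol(\Delta_W)\,\ell^n+o(\ell^n).
$$
\end{lemma}

\begin{proof}
By (2) and polynomial growth, there is $C_1$ such that
\begin{equation}\label{eq_loj}
|\Log x|\le C_1\log\max\big(|W_t(x)|,1/t\big)\qquad(x\in\Gamma_t).
\end{equation}
Expand $\Omega=\bigwedge(d\log|x_i|+i\,d\arg x_i)$. Each term is pulled back by a map whose finite fibers on $\Gamma_t$ have uniformly bounded cardinality. Thus, on the part of $\Gamma_t$ where $|\Log|\le\varrho$ with $\varrho\ge1$, the mass of $\Omega$ is $O(\varrho^n)$ and the mass of the terms containing some $d\arg x_i$ is $O(\varrho^{n-1})$. So all the integrals converge. The first two assertions follow from Stokes' theorem on $\Gamma_t$ and on $\bigcup_{a\le t\le b}\Gamma_t$.

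Enlarge $C_1$ so that the ball of radius $C_1$ contains $\Delta_W$. Where $|\Log x|>C_1\ell$, the function $W_t$ is real and exceeds $1/t$. By \eqref{eq_loj}, this part of the integral tends to zero. Since $|e^{-W_t}|\le e$ on $\Gamma_t$, the substitution $u=-\Log x/\ell$ gives
$$
g(1)=\pm\,\ell^n\int_{|u|\le C_1}\ \sum_{x\in\Gamma_t\cap T_{-\ell u}}\epsilon(x)\,e^{-W_t(x)}\,du+O(\ell^{n-1}),
$$
where $\epsilon(x)$ is the local intersection sign. The sum has a bounded number of terms, and $\sum\epsilon(x)=d$. If $u$ is interior to $\Delta_W$, then $W_t\to0$ uniformly on $T_{-\ell u}$. For almost every $u\notin\Delta_W$, a single monomial dominates and $|W_t|\to\infty$ uniformly on $T_{-\ell u}$, so $W_t\to+\infty$ at the points of $\Gamma_t$. Dominated convergence completes the proof.
\end{proof}

The mass estimate does not use the Newton polytope. It shows that, for any Laurent polynomial $W'$ in $m$ variables and any rapid decay cycle $\Gamma$,
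\begin{equation}\label{eq_upper}
\int_\Gamma e^{-tW'}\Omega=O(\ell^m).
\end{equation}

\subsection{A Chern number of graded matrix factorizations}

Fix $t$, and write $W=W_t$ and $\Gamma=\Gamma_t$. Let $E$ be a $\Z$-graded sum of flat line bundles with holonomy $\pm1$ on $\T\times\T$, whose coordinates we denote by $(x,y)$. We write $\mathsf d$ for the flat connection.

\begin{lemma}\label{lem_chern}
Let $\delta=\sum_{j\ge0}\delta_j$ be an algebraic endomorphism of $E$ with $\deg\delta_j=1-2j$ and $\delta^2=W(y)-W(x)$. Suppose that $(E,\delta_0)$ is, up to a shift, a resolution of a line bundle on the diagonal. Then
$$
\Big|\int_{T_\rho\times\Gamma}e^{W(x)-W(y)}\,\frac{\str\big((\mathsf d\delta)^{2n}\big)}{(2n)!}\Big|=(2\pi)^n|d|.
$$
\end{lemma}

\begin{proof}
Choose $\rho$ so that $Z=T_\rho\times\Gamma$ meets the diagonal transversely at finitely many smooth points. For $s\ge0$ consider Quillen's closed form \cite{Qui}
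$$
\Phi_s=\str\exp\big(-(\mathsf d+\delta+s\delta_0^*)^2\big).
$$
Up to sign, the integral in question is $\int_Z\Phi_0$. Put $\square=\delta_0\delta_0^*+\delta_0^*\delta_0$. Then
$$
(\delta+s\delta_0^*)^2=W(y)-W(x)+s\square+(\text{terms which strictly lower the degree}).
$$
The Duhamel expansion of $\Phi_s$ around $W(y)-W(x)+s\square$ is therefore finite. It bounds $\Phi_s$ and its transgression form by
$$
e^{-\mathrm{Re}\,W(y)-s\kappa}\times(\text{a polynomial in $s$ and }|y_i|^{\pm1}),
$$
where $\kappa$ is the least eigenvalue of $\square$. By \eqref{eq_loj} and Stokes' theorem, $\int_Z\Phi_s$ does not depend on $s$.

Remove from $Z$ small balls around its intersections with the diagonal. On the remainder $\kappa$ is positive, continuous and semialgebraic, so $1/\kappa$ grows at most polynomially. Hence this part of the integral tends to zero as $s\to\infty$.

On a ball, conjugate by the operator which acts on $E^k$ as $s^{k/2}$. This replaces $\delta+s\delta_0^*$ by $s^{1/2}(\delta_0+\delta_0^*)+O(s^{-1/2})$. Deforming the last term to zero changes the integral by a boundary term which is exponentially small in $s$. By \cite{Qui}, the limit is $\pm(2\pi i)^n$ times the Chern character of $(E,\delta_0)$ on the ball relative to its boundary, with a universal sign. This Chern character is the local intersection number with the diagonal, up to a sign common to all the balls. The intersection numbers add up to $\pm d$.
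\end{proof}

\section{Lagrangian Floer theory and disk potentials}

From now on $(X,\omega)$ is closed and simply connected, of dimension $2n$, and $[\omega]=c_1(X)$.

\subsection{Monotone Lagrangian tori}

A Lagrangian torus $L\subset X$ is \emph{monotone} if $\omega=\mu/2$ on $H_2(X,L)$, where $\mu$ is the Maslov class. Put $\Lambda=H_1(L;\Z)$ and identify $L$ with $T=\Lambda_\R/\Lambda$. The resulting trivialization of $TL$ orients all moduli spaces \cite[Chapter 8]{FOOO}.

Let $J_0$ be a generic compatible almost complex structure. For a class $\beta$ with $\mu(\beta)=2$, the $J_0$-holomorphic disks in $\beta$ are simple and regular, and those with one boundary marked point form a closed $n$-manifold \cite{Laz, BC}. The degree $n_\beta$ of its evaluation map to $L$ is invariant under changes of $J_0$ and under Hamiltonian isotopy. The set $\cB=\{\beta: n_\beta\ne0\}$ is finite.

\begin{definition}
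The \emph{disk potential} of $L$ is $W_L=\sum_\beta n_\beta x^{\partial\beta}$. We set
\begin{align*}
\Delta_L&=\{u\in H^1(L;\R):1+\langle u,w\rangle\ge0\text{ for all exponents $w$ of }W_L\},\\
\Delta_L(\eta)&=\{u\in H^1(L;\R):\eta(\beta)+\langle u,\partial\beta\rangle\ge0\text{ for all }\beta\in\cB\}
\end{align*}
for $\eta\in H^2(X,L;\R)$.
\end{definition}

The set $\Delta_L$ is bounded exactly when the origin is interior to the Newton polytope of $W_L$. Clearly $\Delta_L(\mu/2)\subset\Delta_L$.

Fix a Weinstein neighborhood $U$ of $L$. An integral class $\eta\in H^2(X,L;\Z)$ is dual to a closed oriented submanifold $Y\subset X\setminus U$ of codimension two. For a curve $u$ with boundary in $U$ we write $\eta(u)=u\cdot Y$. We use the weighted potential and the weighted quantum product
\begin{equation}\label{eq_weighted}
W=\sum_\beta n_\beta\,t^{\eta(\beta)}x^{\partial\beta},\qquad
\alpha\star\alpha'=\sum_A t^{\eta(A)}(\alpha\star\alpha')_A .
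\end{equation}
The image of $\eta$ in $H^2(X)$ is also denoted by $\eta$.

\subsection{The Floer complex as a matrix factorization}\label{sec_floer}

Let $K\subset U$ be the graph of the differential of $\varepsilon\sum_i\cos2\pi\theta_i$ for a small $\varepsilon$, identified with $T$ by projection. The points of $L\cap K$ are the $2^n$ points of $\frac12\Lambda/\Lambda$, and they are graded by the Morse index. Choose a generic path $I_\tau$ of almost complex structures, equal to $J_0$ near its ends.

A Floer strip $u$ has a boundary arc on $L$ and one on $K$. With the boundary orientation, these arcs have displacement vectors $a(u),a'(u)\in\frac12\Lambda$. Let $\delta$ be the matrix indexed by $L\cap K$ to which each strip of index one contributes
$$
\mathrm{sign}(u)\,t^{\eta(u)}x^{a(u)}y^{a'(u)}.
$$
Because of the half-integer exponents, $\delta$ is an endomorphism of a sum $E$ of flat line bundles with holonomy $\pm1$ on $\T\times\T$. The next statement is the standard description of the Floer complex with universal local systems; see \cite{Oh93, Oh96, Dam, CHL}.

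\begin{proposition}\label{prop_floer}
We have $\delta^2=\pm(W(y)-W(x))$ and $\delta=\sum_{j\ge0}\delta_j$ with $\deg\delta_j=1-2j$. The term $\delta_0$ counts the strips of small area, which stay in $U$. It computes the cohomology of $T$ with coefficients in the local system $x/y$. In particular, $(E,\delta_0)$ is, up to a shift, a resolution of a line bundle on the diagonal.
\end{proposition}

Define the Laurent polynomial $\Ch(x,y)$ by
\begin{equation}\label{eq_ch}
\frac{1}{(2n)!}\str\big((\mathsf d\delta)^{2n}\big)=\Ch(x,y)\,\Omega_x\wedge\Omega_y .
\end{equation}
Changing the sign of $\delta$ on the even part of $E$ changes the sign of $\delta^2$, and changes $\Ch$ at most by a sign. So Lemma~\ref{lem_chern} applies with either sign in Proposition~\ref{prop_floer}.

\section{The volume formula}

\subsection{Statement and consequences}

\begin{theorem}\label{thm_main}
Let $L\subset X$ be a monotone Lagrangian torus such that $\Delta_L$ is bounded. Then $\Delta_L(\mu/2)=\Delta_L$, and
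\begin{equation}\label{eq_main}
\vol\Delta_L(\eta)=\frac1{n!}\int_X\eta^n
\end{equation}
for all $\eta$ in a neighborhood of $\mu/2$ in $H^2(X,L;\R)$. In particular, $n!\vol\Delta_L=\int_Xc_1(X)^n$.
\end{theorem}

Let $G_X(t)=1+\sum_{k\ge2}\langle\psi^{k-2}\pt\rangle_k\,t^k$ be the quantum period of $X$. A \emph{positive Laurent mirror} of $X$ is a real Laurent polynomial $W_0$ in $n$ variables such that $\ct(e^{tW_0})=G_X(t)$, the non-constant coefficients of $W_0$ are non-negative, and the origin is interior to its Newton polytope.

Such mirrors are known for toric Fano manifolds and Fano complete intersections in projective spaces \cite{Giv, Prz}, for Grassmannians \cite{MR}, and for Fano threefolds with very ample anticanonical bundle \cite{ACGK, CCGK}. The sum of two mirrors in separate variables is a mirror of the product.

\begin{theorem}\label{thm_bounded}
If $X$ has a positive Laurent mirror, then $\Delta_L$ is bounded for every monotone Lagrangian torus $L\subset X$.
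\end{theorem}

Both theorems are proved in Section~\ref{sec_volume}.

\begin{example}
For the Gelfand--Zeitlin torus in the $n$-dimensional quadric, the potential computed in \cite{Kim} gives a translate of the simplex $n\ge u_n\ge\dots\ge u_2\ge|u_1|$. Its volume is $2n^n/n!$, and the quadric has $\int c_1^n=2n^n$. By Theorems~\ref{thm_main} and~\ref{thm_bounded}, every other monotone torus in the quadric gives the same volume. For example, Brendel--Piccirilli \cite{BP} associate to an exotic torus in the three-dimensional quadric the polytope $\{\pm u_1\pm u_2-2u_3\ge-1,\ u_3\ge-1\}$, after rescaling. Its volume is $9=54/3!$.
\end{example}

\begin{corollary}\label{cor_markov}
Let $L\subset\CP^n$ be a monotone torus whose Newton polytope is a simplex with vertices $w_0,\dots,w_n$. Then the integers $d_i=|\det(w_j)_{j\ne i}|$ are positive and satisfy
$$
(d_0+\dots+d_n)^n=(n+1)^n\,d_0\cdots d_n .
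$$
\end{corollary}

\begin{proof}
The origin is interior to the simplex by Theorem~\ref{thm_bounded}. The polar dual then has volume $(\sum d_i)^n/(n!\prod d_i)$.
\end{proof}

For $n=2$ this is the equation satisfied by the squares of Markov triples, which index Vianna's tori \cite{Via}.

For the next statement, identify $T^*L$ with $L\times H^1(L;\R)$ so that a class $\beta$ has area $\omega(\beta)+\langle u,\partial\beta\rangle$ on $L\times\{u\}$.

\begin{corollary}\label{cor_full}
Suppose that $\Delta_L$ is bounded. Let $O\subset H^1(L;\R)$ be a convex open neighborhood of the origin. If the inclusion of $L$ extends to a symplectic embedding of $L\times O$ whose image has full volume in $X$, then $\overline O=\Delta_L$. In particular, $\overline O$ is the polar dual of a lattice polytope.
\end{corollary}

\begin{proof}
By \cite{STV}, the flux of a Lagrangian isotopy of $L$ with linear flux lies in $\Delta_L$. So $O\subset\Delta_L$. These convex sets have the same volume by Theorem~\ref{thm_main}.
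\end{proof}

\begin{corollary}\label{cor_hodge}
Suppose that $n\ge2$ and that $X$ contains a monotone torus $L$ with $\Delta_L$ bounded. Then the polytopes $\Delta_L(\eta)$ determine the polynomial $\alpha\mapsto\int_X\alpha^n$ on $H^2(X;\R)$, and every $\alpha\in H^2(X;\R)$ satisfies
$$
\Big(\int_Xc_1^{n-1}\alpha\Big)^2\ \ge\ \int_Xc_1^n\cdot\int_Xc_1^{n-2}\alpha^2 .
$$
\end{corollary}

\begin{proof}
Let $\beta\in\cB$ and let $\gamma$ be a generic loop in $L$. The disks in $\beta$ with a marked point on $\gamma$ sweep out a $3$-chain in $X$ whose boundary represents $\pm n_\beta\,\gamma\wedge\partial\beta\in H_2(L)$. The vectors $\partial\beta$ span $\Lambda_\Q$, so $H_2(L;\Q)\to H_2(X;\Q)$ vanishes. Hence every class in $H^2(X;\R)$ lifts to $H^2(X,L;\R)$, and \eqref{eq_main} gives the first claim.

The polytope $\Delta_L(\frac{\eta+\eta'}2)$ contains $\frac12(\Delta_L(\eta)+\Delta_L(\eta'))$. By the Brunn--Minkowski inequality, $(\int_X\eta^n)^{1/n}$ is concave near $c_1$. Its second derivative in the direction $\alpha$ gives the inequality.
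\end{proof}

\subsection{Relation with other works}

For a toric manifold, \eqref{eq_main} is the classical formula for the volume of the moment polytope. For a projective variety, a family of convex bodies with these volumes is provided by the global Newton--Okounkov body of Lazarsfeld--Musta\c{t}\u{a} \cite{LM}. Theorem~\ref{thm_main} produces such a family from the holomorphic disks of a single Lagrangian torus.

Several ideas in the proof have earlier sources. Regarding moduli spaces of disks as chains in the free loop space goes back to Fukaya \cite{Fuk}; our barycenter map is a finite dimensional model of this for tori. Proposition~\ref{prop_r} extends Tonkonog's period theorem \cite{Ton}, and it parallels the compatibility of the cyclic open-closed map with connections \cite{GPS, Hug}. Proposition~\ref{prop_cardy} is a form of the Cardy relation \cite{Abo, GPS}. The Floer complex was treated as a matrix factorization in \cite{CHL}, and Chern characters of matrix factorizations are studied in \cite{PV}. The tropical reading of period asymptotics in Lemma~\ref{lem_tropical} is in the spirit of \cite{AGIS}.

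The categorical statements in these works detect the critical points of $W_L$ on $\T$. We need identities with Laurent polynomial coefficients, which retain information when there is no critical point, and so we prove them directly.

\section{Disks with barycenter constraints}\label{sec_disks}

\subsection{Chains on a torus}

In this subsection $T=\Lambda_\R/\Lambda$ is any torus and $W=\sum a_wx^w\in\Q[t][\Lambda]$ is arbitrary.

Let $\cC(T)$ be the $\Q$-span of the currents defined by oriented affine simplices with rational vertices. Thus chains are taken modulo subdivision, and degenerate simplices are zero. Addition on $T$ makes $\cC(T)$ a graded commutative differential algebra. Integration of translation invariant forms is a surjective quasi-isomorphism of algebras $I\colon\cC(T)\to\bigwedge\Lambda_\Q$. Hence $\ker I$ is an acyclic ideal.

For $w\in\Lambda$, let $S_w$ be the cycle $\theta\mapsto\theta w$, $0\le\theta\le1$. As currents, $S_{-w}=-S_w$ and $S_wS_{v\pm w}=S_wS_v$.

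Let $H$ be a $\Q[t]$-module. A \emph{constraint} is a family $c=(c_v)_{v\in\Lambda}$ with $c_v\in\cC(T)\otimes H$. For $F=\sum f_wx^w$, put
$$
(Fc)_v=\sum_wf_w\,c_{v+w},\qquad(S_Fc)_v=\sum_wf_w\,S_wc_{v+w},\qquad D=\partial+S_W .
$$
Then $D^2=0$. Let $e\colon\Lambda\to\Lambda$ be a linear map with $e(w)=\pm w$ for each exponent $w$ of $W$, and put $(R_ec)_v=S_{e(v)}c_v$. The identity $S_wS_{e(v+w)}=S_wS_{e(v)}$ gives $(S_W+R_e)^2=0$.

\begin{lemma}\label{lem_exist}
Suppose that elements $\varphi_v\in H$ satisfy
$$
e(v)\otimes\varphi_v+\sum_wa_w\,w\otimes\varphi_{v+w}=0\qquad\text{in }\Lambda\otimes H
$$
for all $v$. Then there is a constraint $c$, consisting of even dimensional chains, with $(D+R_e)c=0$ and $I(c_v)=\varphi_v\in\bigwedge^0\Lambda_\Q\otimes H$.
\end{lemma}

\begin{proof}
Put $B=S_W+R_e$ and $c^0_v=[0]\otimes\varphi_v$. By hypothesis $Bc^0$ is a cycle in $\ker I$, so $Bc^0=-\partial c^2$ with $c^2\in\ker I$. Then $Bc^2$ lies in $\ker I$, and it is a cycle because $B^2=0$ and $\partial B=-B\partial$. Continue in this way and take $c=\sum c^{2j}$.
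\end{proof}

Now choose subspaces $\Pi(v)\subset\Lambda_\Q$ such that $\Pi(v)+\Q w=\Pi(v+w)+\Q w$ for each exponent $w$. Write $T/\Pi(v)$ for the quotient by the corresponding subtorus. We call $c$ \emph{negligible} if each $c_v$ pushes forward to zero on $T/\Pi(v)$.

\begin{lemma}\label{lem_unique}
If $I(c)=0$ and $Dc$ is negligible, then $c$ is the sum of a $D$-boundary and a negligible constraint.
\end{lemma}

\begin{proof}
Multiplication by $S_w$ is dual to the operation on forms which averages along $S_w$ and contracts with $w$. This operation sends forms pulled back from $T/\Pi(v)$ to forms pulled back from $T/(\Pi(v)+\Q w)$, and hence from $T/\Pi(v+w)$. It also preserves translation invariance. So $D$ descends to $\prod_v\cC(T/\Pi(v))\otimes H$ and preserves the product of the kernels of $I$. These kernels are $\partial$-acyclic, and $S_W$ raises the dimension. Removing the component of lowest dimension repeatedly shows that $D$ is acyclic on this product.
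\end{proof}

\subsection{Moduli spaces}\label{sec_moduli}

We return to the monotone torus $L=T$. Choose compatible almost complex structures $J_\varrho$, $\varrho\in[0,1]$, equal to $J_0$ near both ends. Let $\cM_\beta$ be the space of maps $u\colon(\mathbb D,\partial\mathbb D)\to(X,L)$ in the class $\beta$ which are $J_{|z|}$-holomorphic at each point $z$. We do not divide by reparametrizations. The expected dimension is $n+\mu(\beta)$, and the circle acts by rotation. Let
$$
\cN_\beta=\{(u,s)\in\cM_\beta\times(0,1):u(s)\in Y\}.
$$

Lift the loop $\theta\mapsto u(e^{2\pi i\theta})$ to a path $\tilde\gamma$ in $\Lambda_\R$. The \emph{barycenter} of $u$ is
$$
b(u)=\int_0^1\tilde\gamma(\theta)\,d\theta\ \in T .
$$
Rotation by $\phi\in\R/\Z$ adds $\phi\,\partial\beta$ to $b$. Suppose that a sequence converges to a main component $u_0$, with bubble trees of boundary classes $w_i$ at the boundary points $\theta_i$. The lifts $\tilde\gamma$ are then uniformly bounded, and they converge away from the $\theta_i$ to a path which jumps by $w_i$ at $\theta_i$. Hence
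\begin{equation}\label{eq_jump}
b\longrightarrow b(u_0)-\sum_i\theta_iw_i .
\end{equation}

Transversality can be achieved without breaking the rotation symmetry. The next lemma adapts an argument of \cite{FHS}.

\begin{lemma}\label{lem_regular}
Let $u(s,\theta)$, with $\theta\in\R/\Z$, solve $\partial_su+J_s\partial_\theta u=0$ on a cylinder. Suppose that $u$ is not invariant under any non-trivial rotation. Then the points where $\partial_\theta u\ne0$ and $u(s,\theta')\ne u(s,\theta)$ for all $\theta'\ne\theta$ form an open dense set.
\end{lemma}

\begin{proof}
Openness is clear. Critical points of $u$ are isolated, so we may work in a band containing none. Cover the band by countably many compact boxes, forming a basis of neighborhoods, on which $(s,\theta)\mapsto(s,u(s,\theta))$ is an embedding. Suppose that density fails. By Baire's theorem, there is an open subset of one box all of whose points have a partner in a second, disjoint box. On this subset $u(s,\theta)=u(s,h(s,\theta))$ for a smooth function $h\ne\theta$. Differentiating and using the equation gives $\partial_\theta h=1$ and $\partial_sh=0$. So $u$ agrees with a non-trivial rotation of itself on an open set. By unique continuation they agree everywhere, a contradiction.
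\end{proof}

A variation of $J$ supported near the image of such a point affects $u$ only near that point. By the usual argument \cite[\S3.2, \S3.4]{MS}, the universal moduli space of solutions without symmetry is regular, and evaluation at finitely many points is a submersion on it.

Constant disks are regular. Every other solution with symmetry has the form $u(z)=u_1(z^k)$ with $k\ge2$, where $u_1$ has no symmetry and solves the equation for $J_{\varrho^{1/k}}$. Here $\mu(u_1)\le\mu(u)-2$ and $u_1(0)=u(0)$, and $b(u)-b(u_1)$ is a fixed rational point.

We now make generic choices in the following order. First choose the almost complex structures so that all these spaces, for all $k$, are regular. We require the same of their fiber products with Maslov index two $J_0$-disks along the boundary, with simple chains of $J_0$-spheres at the center, and with simple $J_s$-spheres at a point $s\in(0,1)$. The last condition can be met because the disk can be perturbed at radii other than $s$. Next, by Sard's theorem, choose $o\in T$ so that on all these spaces $b+o$ is transverse to every rational simplex. Finally, take $Y$ and all pseudocycles in $X$ generic.

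For a pseudocycle $P$ of even dimension and a rational simplex $\sigma$, consider
\begin{equation}\label{eq_constrained}
\{(u,q)\in\cM_\beta\times\sigma:\ u(0)\in P,\ q-b(u)=o\},
\end{equation}
oriented as a preimage of $o$. In other words, we regard $\cM_\beta$ as a chain in $T$ by means of $-b$, multiply it by $\sigma$, and intersect the product with $o$. We normalize the overall sign so that constant disks count as $+1$ when $P=X$ and $\sigma$ is a point. Define $\#\cM_\beta(P,\sigma)$ to be the signed count when the expected dimension is zero, and to be zero otherwise. For a constraint $c$, put
$$
\langle\cM,P,c\rangle=\sum_\beta t^{\eta(\beta)}\,\#\cM_\beta(P,c_{\partial\beta}).
$$
Define $\langle\dot\cM,P,c\rangle$ in the same way with weights $\eta(\beta)t^{\eta(\beta)}$, and $\langle\cN,P,c\rangle$ using $\cN_\beta$. The Maslov index is bounded in these sums, so they are finite.

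\begin{remark}\label{rem_positive}
We will take $\eta=N\mu/2+\zeta$ with $\zeta$ fixed and $N$ large. Only finitely many classes of curves occur in this section and the next. We may therefore assume that $\eta$ is positive on all of them that have positive Maslov index or Chern number.
\end{remark}

Let $Y\star P$ be the formal sum, with weights $t^{\eta(A)}$, of $Y\cap P$ and the pseudocycles swept out by the simple $J_0$-spheres of class $A$ meeting $Y$ and $P$. It represents the quantum product \cite[Chapters 7, 11]{MS}. In the next lemma, negligible refers to $\Pi(v)=\Q v$, and $W$ is given by \eqref{eq_weighted}.

\begin{lemma}\label{lem_stokes}
After changing the sign of all the $n_\beta$ if necessary, the following hold.
\begin{enumerate}
\item $\langle\cM,P,c\rangle=0$ if $c$ is negligible or a $D$-boundary. If $Dc$ is negligible, then $\langle\cM,P,c\rangle$ depends only on the homology class of $P$.
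\item $\langle\cN,P,Dc\rangle=\langle\cM,P,\dot Wc\rangle-\langle\cM,Y\star P,c\rangle$.
\item $\langle\cN,P,R_{\mathrm{id}}c\rangle=\langle\dot\cM,P,c\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Compactness for $\cM$.} Consider a Gromov limit in a space \eqref{eq_constrained} of expected dimension at most one. By \eqref{eq_jump}, its main component satisfies the barycenter constraint with $\sigma$ enlarged by one parameter for each boundary bubble tree. A tree of Maslov index $\mu_i$ therefore lowers the expected dimension of the main component by at least $\mu_i-1$, and by $\mu_i$ if $w_i=0$.

Each of the following lowers it by at least two:
\begin{itemize}
\item a sphere bubble away from the center;
\item a sphere tree at the center, after reduction to a simple chain joining $u_0(0)$ to $P$;
\item a symmetry of a non-constant main component;
\item convergence to the limit set of $P$.
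\end{itemize}
So the zero-dimensional spaces are finite. Apart from the faces of $\sigma$, the only limits in dimension one have a single disk bubble of Maslov index two.

\emph{Counting ends.} Near such a limit, the gluing theorem \cite{BC, FOOO} identifies the moduli space without the barycenter constraint with a collar of the broken stratum. The map $b$ extends continuously to the end of the collar, where it is smooth and meets the constraint transversely. Truncate the collar at a small generic value of the gluing parameter. By homotopy invariance of the degree, the signed number of solutions on this slice equals the sign of the broken configuration. We use this argument for all the ends below.

\emph{Proof of (1).} By \eqref{eq_jump}, as chains in $T$,
\begin{equation}\label{eq_boundary}
\partial\cM_\beta=(-1)^n\sum_{\beta'}n_{\beta'}\,\cM_{\beta-\beta'}\cdot S_{\partial\beta'} .
\end{equation}
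All Maslov indices are even, so the sign in this formula depends only on $n$ \cite[\S8.3]{FOOO}. We have arranged it to be $(-1)^n$ by the sign change in the statement, which affects none of our polytopes. As $\dim\cM_\beta\equiv n$ modulo $2$, the Leibniz rule gives $\partial(\cM\cdot c)=(-1)^n\cM\cdot Dc$. Hence the count vanishes on $D$-boundaries.

Rotation preserves $u(0)$ and moves $b$ along $v=\partial\beta$. If $v\ne0$, there are therefore no isolated solutions for a simplex tangent to $v$, and two simplices with the same oriented image in $T/\Pi(v)$ give the same count. After subdivision, a negligible chain is a combination of simplices of the first kind and differences of the second kind. So the count vanishes on negligible constraints.

For a bordism $P'$ of pseudocycles, the same analysis gives $\langle\cM,\partial P',c\rangle=\pm\langle\cM,P',Dc\rangle$. Bordism classes of pseudocycles are homology classes \cite{Zin}, which completes the proof of (1).

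\emph{Proof of (2).} As long as the marked point $s$ stays on the main component and in $(0,1)$, the analysis is unchanged. There are three further possibilities.

If the marked point moves onto a sphere bubble at some $s\in(0,1)$, then the main disk is rigid and the sphere has Chern number one. This configuration has expected dimension $-1$, so it does not occur.

If $s\to0$, then the center of the main disk lies on $Y\star P$. Multiply covered or reducible spheres lower the dimension by at least two. The resulting set is finite and regular and has no broken limits, so its count is unchanged by a small generic perturbation of $Y\star P$.

If $s\to1$, then the marked point lies on a bubble tree at $\theta=0$, because $Y\cap L=\emptyset$. This tree does not change the barycenter. It has Maslov index two and the main disk is rigid. The attaching point is then a generic point of $L$, so the tree is a single disk. Disks in a class $\beta'$ contribute $n_{\beta'}\eta(\beta')$.

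To fix the sign of the last term, consider the space $\cM^Y_\beta$ of pairs $(u,z)$ with $z\in\mathbb D$ and $u(z)\in Y$. It maps to $\cM_\beta$ with degree $\eta(\beta)$, and $\cN_\beta$ is its level set $\arg z=0$. Over the stratum \eqref{eq_boundary}, the sheets on which $z$ lies on the bubble have total degree $\eta(\beta')$. On these sheets $\arg z$ is $2\pi$ times the parameter of $S_{\partial\beta'}$. Therefore
\begin{align*}
\partial\cN_\beta={}&(-1)^{n+1}\sum_{\beta'}n_{\beta'}\,\cN_{\beta-\beta'}\cdot S_{\partial\beta'}\\
&+(-1)^n\Big(\sum_{\beta'}n_{\beta'}\eta(\beta')\,\cM_{\beta-\beta'}-\{\text{end at }s=0\}\Big).
\end{align*}
Sphere bubbles carry their complex orientations. Since $\dim\cN_\beta\equiv n+1$, the Leibniz rule gives (2).

\emph{Proof of (3).} The map $(u,s,\phi)\mapsto(u(e^{-2\pi i\phi}\,\cdot\,),se^{2\pi i\phi})$ preserves orientations. It identifies $\cN_\beta\cdot S_{\partial\beta}$ with the part of $\cM^Y_\beta$ where $z\ne0$. The rigid disks being counted do not have their centers on $Y$, and each meets $Y$ in $\eta(\beta)$ points, counted with sign.
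\end{proof}

\subsection{The quantum differential equation}

The classes $\varphi_v=[x^v]\in\cH^\hbar$ satisfy the hypothesis of Lemma~\ref{lem_exist} with $e=\hbar\cdot\mathrm{id}$. Let $c^\hbar$ be the resulting constraint. Then $Dc^\hbar=-\hbar R_{\mathrm{id}}c^\hbar$ is negligible. By Lemma~\ref{lem_stokes}(1), we can define a linear map
$$
r^\hbar_L\colon H^{\mathrm{ev}}(X;\Q)\to\cH^\hbar,\qquad r^\hbar_L(\alpha)=\langle\cM,P,c^\hbar\rangle,
$$
where $P$ is Poincar\'e dual to $\alpha$. We extend it linearly over $\Q[t]$.

\begin{proposition}\label{prop_r}
Let $\alpha\in H^{\mathrm{ev}}(X;\Q)$ have degree zero component $\alpha_0$. Then
$$
r^\hbar_L(1)=[1],\qquad r^\hbar_L(\alpha)\equiv\alpha_0[1]\pmod t,\qquad\nabla r^\hbar_L(\alpha)=r^\hbar_L(\eta\star\alpha).
$$
\end{proposition}

\begin{proof}
Write $c=c^\hbar$. For $P=X$, the dimension formula allows only constant disks and zero-dimensional chains. This gives the first formula. Modulo $t$, only constant disks contribute, and $c_0$ is a cycle homologous to a point with coefficient $[1]$. This gives the second.

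By parts (2) and (3) of Lemma~\ref{lem_stokes},
$$
r^\hbar_L(\eta\star\alpha)=\hbar\langle\dot\cM,P,c\rangle+\langle\cM,P,\dot Wc\rangle .
$$
On the other hand, if $\nabla$ acts on the coefficients of $c$, then
$$
\nabla r^\hbar_L(\alpha)=\hbar\langle\dot\cM,P,c\rangle+\langle\cM,P,\nabla c\rangle .
$$
Put $c'=\nabla c-\dot Wc$. Since $\nabla[x^v]=[\dot Wx^v]$, we have $I(c')=0$. From $D\nabla=\nabla D-\hbar S_{\dot W}$ and $D\dot W=\dot WD$ we get
$$
(Dc')_v=-\hbar S_v\nabla c_v+\hbar\sum_w\dot a_w\,(S_{v+w}-S_w)\,c_{v+w}.
$$
This is negligible, because $S_v$ and $S_{v+w}-S_w$ push forward to zero on $T/\Pi(v)$. By Lemmas~\ref{lem_unique} and~\ref{lem_stokes}(1), $\langle\cM,P,c'\rangle=0$.
\end{proof}

\section{Computing the volume}\label{sec_volume}

\subsection{Counting annuli}

The perturbed torus $K$ of Section~\ref{sec_floer} has the same potential $W$ as $L$. Applying Section~\ref{sec_disks} to it gives spaces $\cM'_\beta$ and maps $r_K^\hbar$. Let $e_i$ be a homogeneous basis of $H^{\mathrm{ev}}(X;\Q)$ with $e_0=1$, and let $e^i$ be the dual basis, so that $e^0=\pt$.

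\begin{proposition}\label{prop_cardy}
In $\cH^+\otimes_{\Q[t]}\cH^-$ we have
$$
\sum_i r_L^+(e_i)\otimes r_K^-(e^i)=\pm[\Ch(x,y)].
$$
\end{proposition}

\begin{proof}
\textbf{Step 1: the moduli space.} Let $\cA$ be the space of pairs $(R,u)$, where $R>0$ and $u\colon[-R,R]\times\R/\Z\to X$ satisfies
$$
\partial_su+J_{R,s}\partial_\theta u=0,\qquad u(R,\theta)\in L,\qquad u(-R,\theta)\in K .
$$
We take $J_{R,s}=J_0$ near $s=\pm R$. For large $R$, we obtain $J_{R,s}$ by gluing the radial families for $L$ and $K$ in the coordinates $e^{2\pi(s-R+i\theta)}$ and $e^{-2\pi(s+R+i\theta)}$. For small $R$, we take $J_{R,s}$ to be the path $I_\tau$ of Section~\ref{sec_floer}, rescaled to the interval $[-R,R]$.

The loops $u(R,\theta)$ and $u(-R,-\theta)$ have classes $(v,v')\in\Lambda\oplus\Lambda$ and barycenters $(b,b')\in T\times T$. Rotation moves the barycenters along $e(v,v')=(v,-v')$.

Capping both loops by disks shows that the area of $u$ is $\mu(u)/2$. So the solutions with $\mu=0$ are the constants at points of $L\cap K$, and they are regular. The other solutions are treated by Lemma~\ref{lem_regular}, as in Section~\ref{sec_moduli}. The expected dimension is $\mu+1$.

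We use constraints on $T\times T$ for the potential $W(x)+W(y)$, and a generic base point $(o,o')$. This defines $\langle\cA,c\rangle$, with weights $t^{\eta(u)}$. Only annuli with $\mu\le2n$ contribute, so the sum is finite. By the rotation symmetry,
\begin{equation}\label{eq_rot}
\langle\cA,R_ec\rangle=0 .
\end{equation}

\textbf{Step 2: the ends at finite $R$ and at $R=\infty$.} We orient the annuli by gluing two disks at their centers. Consider a constrained space of dimension one, so that the constraint has dimension $2n-\mu$. For $R$ in a compact interval, the proof of Lemma~\ref{lem_stokes} shows that the only degeneration is one disk bubble of Maslov index two on either boundary. The signs are those of the product $\cM\times\cM'$, given by \eqref{eq_boundary} and the Leibniz rule. So these ends, together with the boundary of the constraint, contribute $\pm\langle\cA,Dc\rangle$.

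As $R\to\infty$, the annulus breaks into two parametrized disks with the same center. A chain of spheres between them would lower the dimension by at least two. Gluing at an interior node \cite[Chapter 10]{MS} shows that this end contributes $\pm\langle\cM\times\cM',\Delta_X,c\rangle$, where $\Delta_X\subset X\times X$ is the diagonal.

\textbf{Step 3: the end at $R=0$.} After rescaling, the annulus is a Floer strip closed up along a circle of length $1/2R$. A sequence with $R\to0$ converges to a cyclic chain of strips, together with bubbles. Each non-constant strip and each boundary bubble tree sits at some position in $\R/\Z$. Between these positions the boundary loops converge to points of $L\cap K$.

As in \eqref{eq_jump}, the limiting barycenter is a rational affine function of the positions. To meet a generic translate of a constraint of dimension $2n-\mu$, there must be at least $\mu$ independent positions. The indices of the components add up to $\mu$. A non-constant strip has index at least one, and a bubble has index at least two. So the limit consists of exactly $k=\mu$ strips $u_1,\dots,u_k$ of index one, at distinct positions $0<\theta_1<\dots<\theta_k<1$, and there are no bubbles. The same count excludes this end for zero-dimensional spaces.

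Let $z\in L\cap K$ be the point at $\theta=0$. Then
\begin{equation}\label{eq_necklace}
-(b,b')=-(z,z)+\sum_j\theta_j\big(a(u_j),-a'(u_j)\big).
\end{equation}
Conversely, Floer gluing shows that for small $R$ the nearby annuli are parametrized by the positions. Up to a sign depending only on $n$ and $k$, this chart has orientation $(-1)^{|z|}\prod_j\mathrm{sign}(u_j)$. The factor $(-1)^{|z|}$ is the usual Koszul sign from contracting the two copies of the orientation line of $z$ when the chain is closed up; see \cite[Section 11]{Sei} and \cite{Abo}.

Let $\Theta$ be the signed sum of the rational simplices \eqref{eq_necklace}, weighted by $t^{\sum\eta(u_j)}$ and indexed by the total boundary class. Counting all the ends gives
\begin{equation}\label{eq_ends}
\langle\cA,Dc\rangle=\pm\langle\cM\times\cM',\Delta_X,c\rangle\pm\langle\Theta,c\rangle .
\end{equation}

\textbf{Step 4: evaluation.} The elements $[x^v]\otimes[y^{v'}]\in\cH^+\otimes\cH^-$ satisfy the hypothesis of Lemma~\ref{lem_exist} for $e(v,v')=(v,-v')$. Let $c$ be the resulting constraint. Since $Dc=-R_ec$, the left side of \eqref{eq_ends} vanishes by \eqref{eq_rot}.

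The two disks in $\cM\times\cM'$ can be rotated independently. So Lemma~\ref{lem_stokes}(1) holds for this product, with the same proof, for the subspaces $\Pi(v,v')=\Q v\oplus\Q v'$. Both $Dc$ and $D(c^+\times c^-)$ are negligible in this sense, and $I(c)=I(c^+\times c^-)$. By Lemma~\ref{lem_unique} we may replace $c$ by $c^+\times c^-$. We may then replace $\Delta_X$ by its K\"unneth decomposition. Odd classes do not contribute, by parity. Thus
$$
\langle\cM\times\cM',\Delta_X,c\rangle=\pm\sum_ir_L^+(e_i)\otimes r_K^-(e^i).
$$

Every rational translate of $c$ has the same properties as $c$. So $\langle\Theta,c\rangle$ is unchanged under rational translations. As a function of the translation, it is locally constant off finitely many rational hyperplanes. It therefore equals its average over $T\times T$, which is the top degree part of $\pm I(\Theta)\wedge I(c)$.

Since $I(c)$ has degree zero, only cyclic chains with $k=2n$ contribute. The simplex of positions has volume $1/(2n)!$. Hence $\langle\Theta,c\rangle$ is, up to an overall sign, the class of
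$$
\frac1{(2n)!}\sum_{z;\,u_1,\dots,u_{2n}}(-1)^{|z|}\det\big(a(u_j),-a'(u_j)\big)_j\ \prod_j\mathrm{sign}(u_j)\,t^{\eta(u_j)}x^{a(u_j)}y^{a'(u_j)} .
$$
By \eqref{eq_ch}, this is $\pm\Ch(x,y)$.
\end{proof}

\begin{example}
For the equator in $S^2$ we have $W_L=x+1/x$. Taking $\eta=\mu/2$, both sides of Proposition~\ref{prop_cardy} are $\pm t[x+y]$. The integral $\int_0^\infty e^{-t(x+1/x)}dx/x$ is asymptotic to $2\ell$, and $\Delta_L=[-1,1]$.
\end{example}

\subsection{Proof of the volume formula}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Fix $\zeta\in H^2(X,L;\Z)$ and put $V=\sum n_\beta t^{\zeta(\beta)}x^{\partial\beta}$. Its Newton polytope contains that of $W_L$, so Lemma~\ref{lem_cycle} provides cycles $\Gamma_t$ with $d\ne0$. Let $N$ be large enough for Lemma~\ref{lem_tropical} and Remark~\ref{rem_positive}, and put $\eta=N\mu/2+\zeta$. Then $W=t^NV$.

Define $F(\alpha)=g(r_K^-(\alpha))$ for $\alpha\in H^{\mathrm{ev}}(X;\Q)$. By Lemma~\ref{lem_tropical} and Proposition~\ref{prop_r},
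$$
-t\partial_tF(\alpha)=F(\eta\star\alpha),\qquad\eta\star\alpha=\eta\cup\alpha+O(t).
$$
This system has a regular singularity with nilpotent residue at $t=0$. So there is a constant linear functional $F_0$ with $F(\alpha)=F_0(e^{\ell\eta}\cup\alpha)+O(t^{1/2})$. In particular, $F(\pt)\to F_0(\pt)$ and
$$
g(1)=F(1)=F_0(\pt)\,\frac{\ell^n}{n!}\int_X\eta^n+O(\ell^{n-1}).
$$
Comparison with Lemma~\ref{lem_tropical} gives
\begin{equation}\label{eq_compare}
|d|\,\vol\Delta_W=|F_0(\pt)|\,\frac1{n!}\int_X\eta^n .
\end{equation}
Here $\int_X\eta^n>0$, since $\eta/N$ is close to $[\omega]$.

Now apply $p\otimes g$ to Proposition~\ref{prop_cardy}. By Proposition~\ref{prop_floer} and Lemma~\ref{lem_chern},
$$
\Big|\sum_ip\big(r_L^+(e_i)\big)\,F(e^i)\Big|=|d|
$$
for all small $t>0$. By Proposition~\ref{prop_r}, $p(r_L^+(e_i))$ is $1+O(t)$ for $i=0$ and $O(t)$ otherwise. Also $F(e^i)=O(\ell^n)$. Letting $t\to0$, we obtain $|F_0(\pt)|=|d|$. Since $d\ne0$, equation \eqref{eq_compare} becomes
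$$
\vol\Delta_W=\frac1{n!}\int_X\eta^n .
$$

For $\zeta=0$ we have $\Delta_W=N\Delta_L$. This proves $n!\vol\Delta_L=\int_Xc_1^n$.

If $\zeta$ is injective on $\cB$, then no cancellation occurs in the coefficients of $W$, and $\Delta_W=\Delta_L(\eta)$. Hence \eqref{eq_main} holds at $\mu/2+\zeta/N$ for all large $N$. Near $\mu/2$, the function $\vol\Delta_L(\eta)$ is continuous and is polynomial on each of finitely many polyhedral cones with apex $\mu/2$. Each of these polynomials agrees with $\int_X\eta^n/n!$ at infinitely many points on each of a dense set of rays. So \eqref{eq_main} holds near $\mu/2$. Finally, the polytopes $\Delta_L(\mu/2)\subset\Delta_L$ have the same positive volume, so they are equal.
\end{proof}

\subsection{Boundedness}

\begin{proof}[Proof of Theorem~\ref{thm_bounded}]
Let $W_0$ be a positive Laurent mirror. We may assume that its exponents generate the lattice. Let $\mathcal P\in\C[t]\langle\partial_t\rangle$ be a non-zero operator of minimal order annihilating $G_X$. We first show that $\mathcal P$ annihilates
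$$
G_+(t)=\int_{\R_{>0}^n}e^{tW_0}\,\Omega\qquad(t<0).
$$

In logarithmic coordinates, $W_0$ is proper and strictly convex on $\R^n_{>0}$. So it has a unique critical point $x_0$ there, a non-degenerate minimum with value $\lambda_0$. On the compact torus through $x_0$, the function $\mathrm{Re}\,W_0$ attains its maximum only at $x_0$. Write $\mathcal Pe^{t\lambda}=q(t,\lambda)e^{t\lambda}$, where $q$ is a polynomial. By Laplace's method, the expansions of $\mathcal PG_X$ as $t\to+\infty$ and of $\mathcal PG_+$ as $t\to-\infty$ have the form $e^{\lambda_0t}|t|^{-n/2}$ times a formal Laurent series in $1/t$. Up to a non-zero constant it is the same series, namely the Gaussian expansion of $\int q(t,W_0)e^{tW_0}\Omega$ at $x_0$. So the expansion of $\mathcal PG_+$ vanishes.

The push-forward of $\Omega$ under $W_0\colon\R^n_{>0}\to\R$ has a density which is real analytic on $(\lambda_0,\infty)$. Near $\lambda_0$ it is $(\lambda-\lambda_0)^{n/2-1}$ times an analytic function. Let $m$ be the degree of $q$ in $t$. Integration by parts gives
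$$
t^{-m}\,\mathcal PG_+=\int_{\lambda_0}^\infty h(\lambda)e^{t\lambda}\,d\lambda
$$
with $h$ of the same form as the density. By Watson's lemma, $h$ vanishes near $\lambda_0$, and hence everywhere. So $\mathcal PG_+=0$.

On the region $|\Log x|\le\varepsilon\log(1/|t|)$, with $\varepsilon$ small, $tW_0$ tends to zero uniformly. The integrand of $G_+$ is positive, so $G_+(t)\ge C\,(\log1/|t|)^n$ for some $C>0$ as $t\to0^-$.

Now suppose that $\Delta_L$ is unbounded. Then some non-zero $\xi\in\Lambda^*$ is non-negative on all the exponents of $W_L$. Let $W'$ be the sum of the terms of $W_L$ on which $\xi$ vanishes. It is a Laurent polynomial in $n-1$ variables, and $\ct(W_L^k)=\ct(W'^k)$ for all $k$. Tonkonog's theorem \cite{Ton} states that $\ct(e^{tW_L})=G_X$. Hence $G_X=\ct(e^{tW'})$.

The differential module defined by $\mathcal P$ is thus a subquotient of the twisted de Rham module of $tW'$ over $\C(t)$. The solutions of the latter are given by integration over rapid decay cycles \cite{HR}. So, for small negative $t$, every solution of $\mathcal P$ is a linear combination of integrals $\int_\Gamma e^{tW'}\Omega$. By \eqref{eq_upper} these are $O((\log1/|t|)^{n-1})$. This contradicts the lower bound for $G_+$.
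\end{proof}

\section{Final remarks}

Suppose that $X$ is Fano and $\Delta_L$ is bounded. Theorem~\ref{thm_main} says that $\Delta_L$ has the volume required for its toric variety to be a degeneration of $X$. We have not constructed such a degeneration. A natural next question is whether the number of lattice points in $k\Delta_L$ equals $\chi(X,-kK_X)$ for every $k$. Our method gives only the leading term of this identity.

We have proved that $\Delta_L$ is bounded only when $X$ has a positive Laurent mirror. The proof uses just one property of $X$: the minimal differential operator of its quantum period has a solution of size $(\log1/|t|)^n$ near $t=0$. We expect this to hold for every Fano manifold, in which case the volume formula would hold for every monotone torus in every Fano manifold.

\begin{thebibliography}{CCGGK13}

\bibitem[Abo10]{Abo} M. Abouzaid, \emph{A geometric criterion for generating the Fukaya category}, Publ. Math. IH\'ES \textbf{112} (2010).

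\bibitem[AGIS20]{AGIS} M. Abouzaid, S. Ganatra, H. Iritani, and N. Sheridan, \emph{The Gamma and Strominger--Yau--Zaslow conjectures: a tropical approach to periods}, Geom. Topol. \textbf{24} (2020).

\bibitem[ACGK12]{ACGK} M. Akhtar, T. Coates, S. Galkin, and A. Kasprzyk, \emph{Minkowski polynomials and mutations}, SIGMA \textbf{8} (2012).

\bibitem[BC07]{BC} P. Biran and O. Cornea, \emph{Quantum structures for Lagrangian submanifolds}, arXiv:0708.4221.

\bibitem[BCR98]{BCR} J. Bochnak, M. Coste, and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem[BP26]{BP} J. Brendel and A. Piccirilli, \emph{Lagrangian tori in the three-dimensional quadric and mirror symmetry}, with an appendix joint with S. Chanda, arXiv:2611.10108.

\bibitem[CHL19]{CHL} C.-H. Cho, H. Hong, and S.-C. Lau, \emph{Localized mirror functor constructed from a Lagrangian torus}, J. Geom. Phys. \textbf{136} (2019).

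\bibitem[CO06]{CO} C.-H. Cho and Y.-G. Oh, \emph{Floer cohomology and disc instantons of Lagrangian torus fibers in Fano toric manifolds}, Asian J. Math. \textbf{10} (2006).

\bibitem[CKKP24]{CKKP} Y. Cho, M. Kim, Y. Kim, and E. Park, \emph{Cluster algebras and monotone Lagrangian tori}, arXiv:2401.00252.

\bibitem[CCGGK13]{CCGGK} T. Coates, A. Corti, S. Galkin, V. Golyshev, and A. Kasprzyk, \emph{Mirror symmetry and Fano manifolds}, European Congress of Mathematics, Eur. Math. Soc., 2013.

\bibitem[CCGK16]{CCGK} T. Coates, A. Corti, S. Galkin, and A. Kasprzyk, \emph{Quantum periods for 3-dimensional Fano manifolds}, Geom. Topol. \textbf{20} (2016).

\bibitem[Dam12]{Dam} M. Damian, \emph{Floer homology on the universal cover, Audin's conjecture and other constraints on Lagrangian submanifolds}, Comment. Math. Helv. \textbf{87} (2012).

\bibitem[Fai26]{Fai} S. Faisal, \emph{Packing integral Lagrangian tori}, arXiv:2612.00357.

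\bibitem[FHS95]{FHS} A. Floer, H. Hofer, and D. Salamon, \emph{Transversality in elliptic Morse theory for the symplectic action}, Duke Math. J. \textbf{80} (1995).

\bibitem[Fuk06]{Fuk} K. Fukaya, \emph{Application of Floer homology of Lagrangian submanifolds to symplectic topology}, Morse theoretic methods in nonlinear analysis and in symplectic topology, Springer, 2006.

\bibitem[FOOO09]{FOOO} K. Fukaya, Y.-G. Oh, H. Ohta, and K. Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, Parts I and II, AMS/IP, 2009.

\bibitem[GM22]{GM} S. Galkin and G. Mikhalkin, \emph{Singular symplectic spaces and holomorphic membranes}, arXiv:2203.10043.

\bibitem[GPS15]{GPS} S. Ganatra, T. Perutz, and N. Sheridan, \emph{Mirror symmetry: from categories to curve counts}, arXiv:1510.03839.

\bibitem[Giv98]{Giv} A. Givental, \emph{A mirror theorem for toric complete intersections}, Topological field theory, primitive forms and related topics, Birkh\"auser, 1998.

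\bibitem[HR08]{HR} M. Hien and C. Roucairol, \emph{Integral representations for solutions of exponential Gauss--Manin systems}, Bull. Soc. Math. France \textbf{136} (2008).

\bibitem[Hug24]{Hug} K. Hugtenburg, \emph{The cyclic open-closed map, $u$-connections and $R$-matrices}, Selecta Math. \textbf{30} (2024).

\bibitem[Kim21]{Kim} Y. Kim, \emph{Disk potential functions for quadrics}, arXiv:2107.05839.

\bibitem[LM09]{LM} R. Lazarsfeld and M. Musta\c{t}\u{a}, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009).

\bibitem[Laz11]{Laz} L. Lazzarini, \emph{Relative frames on $J$-holomorphic curves}, J. Fixed Point Theory Appl. \textbf{9} (2011).

\bibitem[MR20]{MR} B. R. Marsh and K. Rietsch, \emph{The B-model connection and mirror symmetry for Grassmannians}, Adv. Math. \textbf{366} (2020).

\bibitem[MS12]{MS} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

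\bibitem[NNU10]{NNU} T. Nishinou, Y. Nohara, and K. Ueda, \emph{Toric degenerations of Gelfand--Cetlin systems and potential functions}, Adv. Math. \textbf{224} (2010).

\bibitem[Oh93]{Oh93} Y.-G. Oh, \emph{Floer cohomology of Lagrangian intersections and pseudo-holomorphic disks I}, Comm. Pure Appl. Math. \textbf{46} (1993); addendum, \textbf{48} (1995).

\bibitem[Oh96]{Oh96} Y.-G. Oh, \emph{Floer cohomology, spectral sequences, and the Maslov class of Lagrangian embeddings}, Int. Math. Res. Not. (1996), no.~7.

\bibitem[PV12]{PV} A. Polishchuk and A. Vaintrob, \emph{Chern characters and Hirzebruch--Riemann--Roch formula for matrix factorizations}, Duke Math. J. \textbf{161} (2012).

\bibitem[Prz13]{Prz} V. Przyjalkowski, \emph{Weak Landau--Ginzburg models of smooth Fano threefolds}, Izv. Math. \textbf{77} (2013).

\bibitem[Qui85]{Qui} D. Quillen, \emph{Superconnections and the Chern character}, Topology \textbf{24} (1985).

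\bibitem[Sei08]{Sei} P. Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, Eur. Math. Soc., 2008.

\bibitem[STV24]{STV} E. Shelukhin, D. Tonkonog, and R. Vianna, \emph{Geometry of symplectic flux and Lagrangian torus fibrations}, J. Topol. \textbf{17} (2024).

\bibitem[Ton18]{Ton} D. Tonkonog, \emph{String topology with gravitational descendants, and periods of Landau--Ginzburg potentials}, arXiv:1801.06921.

\bibitem[VW26]{VW} S. Venugopalan and C. T. Woodward, \emph{Tropical disk potential for almost toric manifolds}, arXiv:2604.03161.

\bibitem[Via16]{Via} R. Vianna, \emph{Infinitely many exotic monotone Lagrangian tori in $\CP^2$}, J. Topol. \textbf{9} (2016).

\bibitem[Zin08]{Zin} A. Zinger, \emph{Pseudocycles and integral homology}, Trans. Amer. Math. Soc. \textbf{360} (2008).

\end{thebibliography}
\end{document}
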